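\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Lp}{{\mathbb{L}^p}}
\newcommand{\Lt}{{\mathbb{L}^2}}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1}.}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Lifetime of a droplet]{The lifetime of a droplet in the three-dimensional stochastic Allen-Cahn equation at fixed noise strength}
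\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the renormalized Allen-Cahn equation with space-time white noise in three dimensions, also known as the dynamical $\Phi^4_3$ model. The noise strength is small but fixed, and the system size tends to infinity. We prove that a droplet of the minus phase, which fills a box of side $L$ surrounded by a positive field, disappears after a time $L^2$, up to factors $\sqrt{\log L}$ in both directions. This is the law predicted by Lifshitz and by Allen and Cahn. We also prove that flat transition layers are not pinned, at any noise strength: up to the same logarithmic factor, a weak field moves them with a speed at least proportional to the field.

The proof drags the droplet away with a moving obstacle. Its main ingredient is a bound on the friction of the obstacle, which comes from translation invariance and the comparison principle and needs no information on the shape of the layer.
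\end{abstract}

\maketitle

\section{Introduction}

This paper is about the motion of transition layers in the equation
\begin{equation}\label{e:AC}
\partial_t u=\Delta u-V'(u)+\infty\cdot u+\sqrt{2\eps}\,\eta,\qquad V(u)=(1-u^2)^2,
\end{equation}
in three space dimensions. Here $\eta$ is space-time white noise and $\infty\cdot u$ stands for the usual counterterm.

In one dimension, Otto, Weber and Westdickenberg \cite{OWW} analyzed how the energy of a transition layer competes with the entropy supplied by a large system. There the noise has to tend to zero as the system grows, since otherwise layers appear everywhere. In three dimensions two phases survive at a fixed small value of $\eps$ \cite{FSS,CGW}. One can therefore ask the question for which the equation was introduced: \emph{at a fixed temperature, how quickly does a large droplet of one phase dissolve in the other?}

The prediction of Lifshitz \cite{Lif} and of Allen and Cahn \cite{AC} is that the layer moves with a speed proportional to its curvature. A droplet of diameter $L$ should thus live for a time of order $L^2$. The heuristic is a balance of two forces per unit area. The \emph{surface tension} pulls with a force of order $1/L$, and the \emph{friction} resists with a force proportional to the speed.

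The first force is a property of the invariant measure. The second one is the obstacle to a proof. At fixed $\eps$, a layer of area $L^2$ carries a positive density of overhangs and handles, and the bulk contains a positive density of small droplets. The solution is not uniformly close to any deterministic profile, and one has to rule out that these defects trap the layer. We do this by an inequality that does not look at the layer at all.

\subsection{Set-up and notation}

We use the variable $\ph=u/\sqrt\eps$ and define \eqref{e:AC} by lattice approximation. Let $N$ and $1/a$ be powers of two and let $\T=a\Z^3/N\Z^3$. We write $\int f=a^3\sum_{x\in\T}f(x)$ and $\ph(f)=\la \ph,f\ra=\int\ph f$, and we denote the associated norms by $\|\cdot\|_p$. Gradients $\nabla$ of functions on $\R^\T$, white noise, and Brownian motion all refer to this scalar product. We set $\tau_zf=f(\cdot+z)$ and $\partial_if=(\tau_{ae_i}f-f)/a$.

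For an external field $H\colon\T\to\R$, the energy is
\[
E_H(\ph)=\int\Big(\frac12|\partial\ph|^2+\eps\ph^4-2\ph^2+\frac{c_a}2\ph^2-H\ph\Big).
\]
Here $c_a$ is the lattice counterterm at reference mass one, normalized as in \cite{CGW}. With $\lambda=4\eps$, and with $G_r$ the kernel of $(r-\Delta)^{-1}$ on $\T$, it satisfies
\begin{equation}\label{e:counter}
c_a=c_a(1)+O(1),\qquad c_a(m):=-3\lambda G_{m^2}(0)+6\lambda^2\|G_{m^2}\|_3^3 .
\end{equation}
The \emph{dynamics with field $H$} is
\begin{equation}\label{e:dyn}
d\ph_t=-\nabla E_H(\ph_t)\,dt+\sqrt2\,d\mathsf B_t,
\end{equation}
where $\mathsf B$ is a Brownian motion. Its reversible measure is $\mu_H=Z(H)^{-1}e^{-E_H}d\ph$. The mean of $\ph$ under a measure $\rho$ is denoted by $m^\rho$, and $m^H:=m^{\mu_H}$. For a constant field $b$, the function $m^b$ is a constant, which we call $m_N(b)$.

A \emph{unit cube} is a set $\square=j+[0,1)^3$ with $j\in\Z^3$, and $\ph(\square)$ is the average of $\ph$ over it.

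\begin{notation}
We fix a field strength $B>0$, and all fields are bounded by $2B$ unless stated otherwise. Constants $C$ may depend on $\eps$, on $B$, and on the accuracy $\delta$ below, but not on $a$, $L$ or $N$. Further dependence is shown by subscripts. The side $N$ is always assumed to be large. The mesh $a$ is always assumed to be small \emph{depending on $N$}, and $o(1)$ refers to $a\downarrow0$. We write $\|\cdot\|_\Lp$ for the norms of random variables, $\preceq$ for stochastic domination, and $\Ent$ for relative entropy.
\end{notation}

\subsection{Main results}

Let $L$ and $n$ be powers of two, $N=nL$, and $\Lambda=[0,L)^3$. Plus boundary conditions for the box $\Lambda$ are imposed by the field
\[
H^{\rm wall}=B\,\mathbf 1_{\T\setminus\Lambda}.
\]
We prepare a droplet by also applying the field $-B$ in $\Lambda$, and we switch this field off at time zero. Thus $\ph_0$ has law $\mu_{H^{\rm wall}-B\mathbf 1_\Lambda}$ and $\ph_t$ follows the dynamics with field $H^{\rm wall}$. No field acts inside $\Lambda$. The expected volume fraction of the droplet is
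\[
\theta(t)=L^{-3}\,\E\,\#\{\square\subset\Lambda\colon\ph_t(\square)<0\}.
\]

\begin{theorem}[Lifshitz's law]\label{t:lif}
For every $\delta\in(0,1/2)$ there is $\eps_0>0$ with the following property. Fix $\eps\le\eps_0$, $B>0$, and a sufficiently large $n$. Then there is $C_n<\infty$ such that, for all sufficiently large $L$ and all sufficiently small $a$,
\begin{align}
\theta(t)&\le\delta&&\text{for }\ t\ge C_nL^2\sqrt{\log L},\label{e:up}\\
\theta(t)&\ge1-\delta&&\text{for }\ t\le \frac{L^2}{C_n\sqrt{\log L}}.\label{e:low}
\end{align}
\end{theorem}

The second result concerns flat layers that are driven by a field instead of by curvature. It holds at every noise strength.

\begin{theorem}[No pinning]\label{t:flat}
Fix any $\eps>0$ and $B>0$. Let $0<b\le B$ and let $S=\{0\le x_3<N/8\}$. Run the dynamics with constant field $b$, starting from the equilibrium for the field that equals $-B$ on $S$ and $b$ elsewhere. Then, for $t\ge N$,
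\begin{equation}\label{e:flat}
\frac1{|S|}\int_S\E\ph_t\ \ge\ m_N(b/2)-\frac Cb\Big(\frac1N+\frac{N\sqrt{\log N}}t\Big),
\end{equation}
with $C$ independent of $b$, $t$, $N$ and $a$.
\end{theorem}

In the two-phase region, $m_N(b/2)$ is bounded below when $bN$ is large. A slab of thickness $N/8$ is then invaded within a time of order $N\sqrt{\log N}/b$. This is a feature of the continuum. In the Ising model on $\Z^3$ at low temperature, a horizontal layer is rigid, and it is expected to move at a speed that is exponentially small in $1/b$.

\begin{remark}
The lattice dynamics approximates the solution of \eqref{e:AC} as $a\downarrow0$; see \cite{HM,ZZ}. Our constants do not depend on $a$. Moreover, we prove \eqref{e:up} and \eqref{e:low} through Lipschitz functions of the variables $\ph(\square)$ that dominate the numbers of cubes to be estimated. The bounds therefore hold for every continuum limit. By comparison, \eqref{e:up} and \eqref{e:flat} also hold for every initial law that dominates the given one.
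\end{remark}

\begin{remark}
At fixed $\eps$, a positive fraction of the unit cubes has the wrong sign even in equilibrium, so $\eps_0$ has to depend on $\delta$. We do not remove the logarithms or identify a limiting motion by mean curvature. Nor do we estimate the mixing time in total variation.
\end{remark}

\subsection{Methods: moving obstacles, friction, and noisy observations}

A negative field can only slow down the disappearance of the droplet. We are therefore free to hold the droplet with an \emph{obstacle}, that is, a region of negative field, and to retract the obstacle with a speed $v$ of our choice. If the system stays near its instantaneous equilibrium, the droplet leaves together with the obstacle. The relative entropy with respect to this equilibrium is at most the work done against friction.

Two facts control the friction. First, since the field increases in time, the density $g$ of the process with respect to the instantaneous equilibrium is a \emph{decreasing} function of $\ph$. Hence $\E\int|\nabla\log g|$ is exactly the rate at which the total magnetization grows. Second, translation invariance identifies the friction force, formally, with $\E\int\partial_3\ph\,\nabla\log g$. If $\partial_3\ph$ were bounded, we would get
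\begin{equation}\label{e:heur}
\text{friction force}\ \le\ C\,\frac d{dt}\int\E\ph_t .
\end{equation}
The dissipated work would then be at most $CvL^3$. Leaving the droplet behind costs an entropy of order $L^2$, so a speed of order $1/L$ is slow enough.

In reality $\partial_3\ph$ has regularity $-\frac32-$. We replace $\ph$ by its conditional expectation given an observation of $\ph$ in white noise. This is a H\"older continuous function. A one-sided correlation inequality shows that the gradient of a conditioned monotone function has almost one derivative in $L^1$. These two facts suffice for \eqref{e:heur}, with $C\sqrt{\log N}$ in place of $C$. No solution theory for singular equations is needed.

\subsection{Background literature and related results}

The one-dimensional equilibrium picture of \cite{OWW} was refined to a Poisson limit in \cite{BBD}. In higher dimensions, curvature flows have been derived from Allen-Cahn equations with regular noise that is scaled together with the width of the layer; see \cite{Fu,XZ}. They have also been derived from spin systems in a mean-field limit \cite{DOPT}. Those derivations rely on closeness to a deterministic profile. The conjectural picture at fixed temperature is described in \cite{HF,Sp}.

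For the dynamical $\Phi^4_3$ model, Peroni and Weber \cite{PW} recently proved exponential ergodicity in the entire high-temperature phase. At low temperature, Chandra, Gunaratnam and Weber \cite{CGW} proved surface-order large deviations and deduced that switching between the phases on a torus is exponentially slow. We are not aware of an earlier polynomial bound on the lifetime of a droplet for \eqref{e:AC} at fixed noise strength.

Lifshitz's law has been studied mostly for the Glauber dynamics of the Ising model. At \emph{zero} temperature it is known up to logarithms in three dimensions \cite{CMST}, and with the limiting motion in two \cite{LST}. At positive temperature in two dimensions, \cite{MT} gives a stretched exponential and \cite{LMST} a quasi-polynomial upper bound. Those two results concern the mixing time, which is a finer quantity than ours. Bounds in the opposite direction were obtained in \cite{BM}, and our proof of \eqref{e:low} uses a coarse-grained test function in the same spirit.

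Several ideas below have precedents. The monotonicity of the density underlies the censoring inequality of Peres and Winkler \cite{PeW}. Estimating the lag behind a moving equilibrium by a friction is familiar from finite-time thermodynamics \cite{SC} and from annealed sampling \cite{GTC}. Conditioning on noisy observations is Eldan's stochastic localization \cite{El}. In the form of the Polchinski flow, it was combined with the inequality of Ding, Song and Sun \cite{DSS} by Bauerschmidt and Dagallier \cite{BD}. The contour estimate in Lemma~\ref{l:contour} is of the type proved in \cite{DP}.

\subsection{Organization}
Section~\ref{s:static} collects facts about the invariant measures. Section~\ref{s:dyn} states the friction bound and deduces the estimate for a moving obstacle. The two theorems are proved in Sections~\ref{s:lif} and~\ref{s:flat}. The static lemmas and the friction bound are proved in Section~\ref{s:lemmas}.

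\section{Static preliminaries}\label{s:static}

\subsection{Results from the literature}
For $r\ge0$ and an arbitrary $J\in\R^\T$, let $\mu_{r,J}$ be the probability measure proportional to $e^{-E_J(\ph)-r\|\ph\|_2^2/2}d\ph$. Set $S_r(x)=\mu_{r,0}(\ph(0)\ph(x))$ and $\chi_r=\int S_r$. We use the following results.

\medskip\noindent\textbf{(K1) Correlation inequalities.} The measures $\mu_{r,J}$ satisfy the FKG inequality. In particular, multiplying one of them by an increasing density raises it in the order $\preceq$, and multiplying by a decreasing density lowers it. The Griffiths and Lebowitz inequalities hold for $J=0$, and $m_N$ is concave on $[0,\infty)$ by the GHS inequality; see \cite{GJ}. For every $J$,
\begin{equation}\label{e:DSS}
0\le\Cov_{r,J}(\ph(x),\ph(y))\le S_r(x-y).
\end{equation}
This is due to \cite{DSS}; see \cite[Section 2]{BD} for the $\ph^4$ model.

\medskip\noindent\textbf{(K2) Reflection positivity} \cite{FSS,FILS}\textbf{.} If $b$ is constant and $\int f=0$, then
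\[
\mu_{r,b}(e^{\ph(f)})\le e^{\la f,(-\Delta)^{-1}f\ra/2}.
\]
Next, tile $\T$ by $n^3$ cubes of side $L$, with $n$ even. Let $F_i\ge0$ depend on $\ph$ in the $i$-th cube, and let $F_i^\otimes$ be the product of its $n^3$ reflected copies. Then the chessboard estimate $\mu_0(\prod_iF_i)\le\prod_i\mu_0(F_i^\otimes)^{1/n^3}$ holds.

\medskip\noindent\textbf{(K3) Weak coupling} (\cite{BFS}; see \cite[Section 4]{BD} for tori)\textbf{.} For small $\lambda$, the two-point function $S$ of the model with potential $\frac\lambda4\ph^4+\frac12(1+c_a(1))\ph^2$ satisfies $\|S-G_1\|_1\le C\lambda$. The bound is uniform in the mesh and in the side length, provided the latter is at least one.

\medskip\noindent\textbf{(K4) Ultraviolet stability} (\cite{Pa,SS}; see also the volume-uniform estimates in \cite{BG,CGW})\textbf{.} For every $\eps>0$ and every constant $b$, we have $\log(Z(b)/Z(0))\le C_bN^3$.

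\medskip\noindent\textbf{(K5) The Peierls bound} \cite{CGW}\textbf{.} Call a unit cube \emph{good} if $\ph(\square)\ge1$ for it and all its neighbors, or if $\ph(\square)\le-1$ for it and all its neighbors. Otherwise call it \emph{bad}. For every $p_0>0$ there is $\eps_0>0$ such that, for $\eps\le\eps_0$ and every set $\mathcal S$ of unit cubes,
\[
\mu_0(\text{all cubes in $\mathcal S$ are bad})\le p_0^{|\mathcal S|}.
\]

For fixed $N$, continuum versions of (K4) and (K5) pass to small $a$ by the convergence of the lattice measures. Only (K5) needs small noise.

\subsection{Four lemmas}
The first lemma is an a priori bound.

\begin{lemma}\label{l:mom}
Suppose that $\ph$ has law $\rho$ with $\mu_{-2B}\preceq\rho\preceq\mu_{2B}$. Then $|m^\rho|\le C$, and for $\zeta\ge0$ and $p\ge2$,
\[
\|\ph(\zeta)\|_\Lp\le C\sqrt p\,\big(\|\zeta\|_1+\|\zeta\|_{6/5}\big).
\]
In particular, $|\log Z(H)-\log Z(H')|\le C\|H-H'\|_1$.
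\end{lemma}

The second one says that the free energy is additive up to surface terms.

\begin{lemma}\label{l:add}
Let $Q$ be a cube of side $L\in[1,N/2]$. Let $H_1,H_2$ be obtained from $H,H'$ by exchanging their restrictions to $Q$. Then
\[
\Big|\log\frac{Z(H_1)Z(H_2)}{Z(H)Z(H')}\Big|\le CL^2 .
\]
\end{lemma}

Consequently, if the field on $Q$ is changed from one constant to another, the change of $\log Z$ does not depend on the field outside $Q$, up to an error $CL^2$. The next lemma decouples the box from its surroundings at the same cost.

\begin{lemma}\label{l:box}
Let $H=H^{\rm wall}+b\mathbf 1_\Lambda$ with $|b|\le B$, and let $F\ge0$ depend on $\ph|_\Lambda$. Then $\mu_H(F)\le e^{CL^2}\mu_b(F^\otimes)^{1/n^3}$.
\end{lemma}

The last lemma expresses the positivity of the surface tension. We regard sets as collections of unit cubes, and $\T$ as the cube $[0,N)^3$.

\begin{lemma}\label{l:contour}
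Let $\gamma>0$ and let $\eps$ be small depending on $\gamma$. To every cube $Q$ one can assign a random set $\Ex(Q)\subset Q$ with the following properties.
\begin{enumerate}
\item Either $\ph(\square)\ge1$ on all of $Q\setminus\Ex(Q)$, or $\ph(\square)\le-1$ on all of $Q\setminus\Ex(Q)$.
\item Let $Q_i$ be disjoint cubes. Let $U_i\subset Q_i$ contain at most $l$ unit cubes in each row parallel to $e_1$. Then
\[
\mu_0\Big(\exp\Big(\frac1l\sum_i|\Ex(Q_i)\cap U_i|\Big)\Big)\le\exp\Big(\frac\gamma l\sum_i|U_i|\Big).
\]
\end{enumerate}
\end{lemma}

\section{Dynamic preliminaries}\label{s:dyn}

Everything in this section holds for all $\eps>0$.

\subsection{Friction}
The system \eqref{e:dyn} is cooperative. Hence solutions driven by the same noise stay ordered if their initial data and their (possibly time-dependent) fields are ordered. In particular, the semigroup preserves monotone functions. For $\rho=g\mu_H$, set
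\[
\V(\rho)=\rho\big(\|\nabla\log g\|_1\big),\qquad\I(\rho)=\rho\big(\|\nabla\log g\|_2^2\big).
\]
Let $\rho_t=g_t\mu_H$ be the law of the dynamics with field $H$, and suppose that $g_0$ is nonincreasing. By reversibility, $g_t$ is the image of $g_0$ under the semigroup, so it is nonincreasing as well. Therefore
\begin{equation}\label{e:rates}
\begin{gathered}
\frac d{dt}m^{\rho_t}=-\mu_H(\nabla g_t)\ge0,\qquad\frac d{dt}\int m^{\rho_t}=\V(\rho_t),\\
\frac d{dt}\Ent(\rho_t|\mu_H)=-\I(\rho_t).
\end{gathered}
\end{equation}

The following rigorous version of \eqref{e:heur} is the central estimate of the paper. It is proved in Subsection~\ref{ss:fric}.

\begin{proposition}[Friction bound]\label{p:fric}
Suppose that $|H|,|\partial_3H|\le2B$. Let $\rho=g\mu_H$ be a probability measure with $g$ smooth, positive and nonincreasing. Assume that $\rho\succeq\mu_{-2B}$ and $\Ent(\rho|\mu_H)\le N^4$. Then
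\[
\big|\la\partial_3H,m^H-m^\rho\ra\big|\le C\sqrt{\log N}\;\V(\rho)+\frac{1+\I(\rho)}N .
\]
The required smallness of $a$ does not depend on $H$ or $g$.
\end{proposition}

\subsection{A moving obstacle}\label{ss:obst}
Write $x=(x',x_3)$ with $x_3\in[-1,N-1)$. Let $\Omega$ be either $[0,L)^2$ or the whole horizontal torus. Let $H^0=H^0(x')$ take values in $[0,B]$ and be constant on $\Omega$. Let $\iota$ be the ramp that rises linearly from $0$ to $1$ on $[-\frac12,\frac12]$. For $\ell\in a\Z\cap[0,N/2]$, an obstacle of length $\ell$ is described by
\[
H^\ell(x)=H^0(x')-2B\mathbf 1_\Omega(x')\big(\iota(x_3)-\iota(x_3-\ell)\big),\qquad\Psi(\ell)=\log\frac{Z(H^\ell)}{Z(H^0)}.
\]
With $f^\ell=2B\mathbf 1_\Omega\,(\partial_3\iota)(x_3-\ell)\ge0$, we have
\[
H^{\ell-a}=H^\ell+af^\ell,\qquad\partial_3H^\ell=f^\ell-f^0 .
\]
Since $H^\ell-af^0$ is a translate of $H^{\ell+a}$,
\begin{equation}\label{e:slope}
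\Psi(\ell+a)-\Psi(\ell)=\log\mu_{H^\ell}\big(e^{-a\ph(f^0)}\big)=-a\la f^0,m^{H^\ell}\ra+O_N(a^2).
\end{equation}
The middle expression is nondecreasing in $\ell$ by FKG. Hence $\Psi$ is convex, with $\Psi(0)=0$, and
\[
\omega(D):=\frac{\Psi(4D)}{4D}-\frac{\Psi(D)}D\ge0 .
\]

Replacing the ramps by sharp steps changes $\Psi$ by at most $C|\Omega|$. A sharp obstacle can be built one cube of side $L$ at a time. Thus Lemma~\ref{l:add} gives a number $e$, independent of $k$, such that $|\Psi(kL)-ke|\le Ck|\Omega|$. It follows that
\begin{equation}\label{e:omega}
\sum_{j=0}^{K-1}\omega(4^jL)\le\frac{C|\Omega|}L\qquad\text{whenever }4^KL\le N/2 .
\end{equation}

\begin{proposition}\label{p:drag}
Let $D\le N/8$ be a positive integer, $T\ge N$, and $\Lambda_D=\Omega\times[D,2D)$. There is a probability measure $\rho$ with the following properties.
\begin{enumerate}
\item It is dominated by the law at time $T$ of the dynamics with any field $H\ge H^0$, started from any law that dominates $\mu_{H^{3D}}$.
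\item For every Lipschitz function $X$ with $-B\mathbf 1_{\Lambda_D}\le\nabla X\le0$,
\begin{equation}\label{e:drag}
\rho(X)\le\log\mu_{H^0}(e^X)+10D\,\omega(D)+C\frac DT N^3\sqrt{\log N}+1 .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
\step1 Set $v=2D/T\le1$. Start from $\mu_{H^{3D}}$ with $\ell=3D$. Run the dynamics with field $H^\ell$ for a time $a/v$, replace $\ell$ by $\ell-a$, and repeat. At time $T$ we reach $\ell=D$. Let $\rho_t$ be the law of this process and let $\rho=\rho_T$. Property (1) follows by comparison.

Each replacement multiplies the density $d\rho_t/d\mu_{H^\ell}$ by a constant times $e^{-a\ph(f^\ell)}$. This density is therefore nonincreasing at all times, and \eqref{e:rates} applies. We also have $\mu_{H^{3D}}\preceq\rho_t\preceq\mu_{H^\ell}$.

\step2 We estimate the entropy. Let $d_t=m^{H^\ell}-m^{\rho_t}\ge0$. A replacement at time $t$ increases $\Ent(\rho_t|\mu_{H^\ell})$ by
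\[
\Psi(\ell-a)-\Psi(\ell)-a\la f^\ell,m^{\rho_t}\ra=a\la f^\ell,d_t\ra+O_N(a^2).
\]
By Lemma~\ref{l:mom}, the entropy never exceeds $CN^3\le N^4$, so Proposition~\ref{p:fric} is available. Between replacements, $d_t$ decreases in $t$. Hence $a\la f^\ell,d_t\ra$ is at most $v$ times the integral of $\la f^\ell,d_\cdot\ra$ over the preceding interval. Summing over the replacements gives
\begin{equation}\label{e:balance}
\Ent(\rho|\mu_{H^D})\le\int_0^T\Big(v\la\partial_3H^\ell,d_t\ra+v\la f^0,d_t\ra-\I(\rho_t)\Big)dt+o(1).
\end{equation}

By convexity, the slopes of $\Psi$ on $[D,3D+a]$ lie between $\Psi(D)/D$ and
\[
\frac{\Psi(4D)-\Psi(3D)}D\le\frac{\Psi(D)}D+4\omega(D).
\]
Together with \eqref{e:slope}, this bounds the force on the fixed end of the obstacle:
\[
\la f^0,d_t\ra\le\la f^0,m^{H^\ell}-m^{H^{3D}}\ra\le4\omega(D)+o(1).
\]
To the first term in \eqref{e:balance} we apply Proposition~\ref{p:fric}. The resulting term $v\I/N$ is absorbed by $-\I$. By \eqref{e:rates}, we have $\int_0^T\V(\rho_t)\,dt=\int(m^{\rho_T}-m^{\rho_0})\le CN^3$. Therefore
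\begin{equation}\label{e:ent}
\Ent(\rho|\mu_{H^D})\le8D\,\omega(D)+CvN^3\sqrt{\log N}+1 .
\end{equation}

\step3 We remove the remaining obstacle. Let $o=H^0-H^D\ge0$ and $o'=H^D-H^{2D}$. Then $o'$ is a translate of $o$, and $o'\ge B\mathbf 1_{\Lambda_D}$. So $X+\ph(o')$ is nondecreasing, and the probability measure $\tilde\mu\propto e^X\mu_{H^0}$ dominates $\mu_{H^0-o'}$. Hence
\[
\frac{\mu_{H^D}(e^X)}{\mu_{H^0}(e^X)}=\frac{\tilde\mu(e^{-\ph(o)})}{\mu_{H^0}(e^{-\ph(o)})}\le\frac{\mu_{H^0-o'}(e^{-\ph(o)})}{\mu_{H^0}(e^{-\ph(o)})}=e^{\Psi(2D)-2\Psi(D)}\le e^{2D\omega(D)} .
\]
The entropy inequality $\rho(X)\le\Ent(\rho|\mu_{H^D})+\log\mu_{H^D}(e^X)$ and \eqref{e:ent} now give \eqref{e:drag}.
\end{proof}

\section{Proof of Theorem~\ref{t:lif}: the lifetime of a droplet}\label{s:lif}

Set $\alpha=\delta/4$ and $\gamma=\alpha^2/4$, and choose $\eps_0$ according to Lemma~\ref{l:contour}. Let $\sigma(y)=\max(-1,\min(y,1))$. For a set $Q$ of unit cubes, let $\sigma_Q$ be the average of $\sigma(\ph(\square))$ over $\square\subset Q$. By \eqref{e:rates} and comparison, the law of $\ph_t$ increases in $t$, so $\theta$ is nonincreasing.

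\begin{center}\textbf{Upper bound.}\end{center}

\step1 We use Subsection~\ref{ss:obst} with $\Omega=[0,L)^2$ and $H^0=B\mathbf 1_O$, where $O=\{x'\notin\Omega\}$ is the complement of a vertical tube. By \eqref{e:omega}, there is an integer $K$, independent of $L$ and $n$, with the following property. If $n\ge2\cdot4^K$, then some $D\in\{L,4L,\dots,4^{K-1}L\}$ satisfies
\begin{equation}\label{e:pigeon}
10\,\omega(D)\le\alpha L .
\end{equation}
Fix such a $D$. Let $\vartheta(y)=\max(0,\min(1-y,1))$ and
\[
X=\frac1L\sum_{\square\subset\Lambda_D}\vartheta(\ph(\square))\in[0,LD].
\]
For $L\ge1/B$, this function is admissible in Proposition~\ref{p:drag}.

The set $\Lambda_D$ consists of $D/L$ translates of $\Lambda$. For each of them, the correspondingly translated droplet process satisfies the hypotheses of Proposition~\ref{p:drag}(1). Since $\vartheta=1$ on the negative axis, we get
\begin{equation}\label{e:thetaX}
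\theta(T)\le\frac{\rho(X)}{LD}.
\end{equation}

\step2 We claim that
\begin{equation}\label{e:LD}
\mu_{H^0}(e^X)\le6\,e^{\gamma LD}.
\end{equation}
Let $w=\exp(B|O|\min(\sigma_O,0))\le1$. Then $0\le\nabla\log w\le H^0$, so $\mu_{H^0}$ dominates the probability measure proportional to $w\mu_0$. By symmetry, $\mu_0(w)\ge1/2$. As $X$ is nonincreasing, $\mu_{H^0}(e^X)\le2\mu_0(we^X)$. We split this expectation into three parts according to the set $\Ex=\Ex(\T)$.
\begin{itemize}
\item Suppose that $\ph(\square)\ge1$ outside $\Ex$. Then $X\le|\Ex\cap\Lambda_D|/L$. By Lemma~\ref{l:contour} with $l=L$, this case contributes at most $e^{\gamma LD}$.
\item Suppose that $\ph(\square)\le-1$ outside $\Ex$ and that $|\Ex|\le N^3/4$. Then $|O|\sigma_O\le-N^3/4$, so $we^X\le1$ for large $L$.
\item The event $|\Ex|>N^3/4$ has probability at most $e^{-N^2/8}$, by Lemma~\ref{l:contour} with $l=N$. Since $X\le LD\le N^2/8$, it contributes at most $1$.
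\end{itemize}
This proves \eqref{e:LD}.

\step3 Combining \eqref{e:drag}, \eqref{e:pigeon}, \eqref{e:thetaX} and \eqref{e:LD} gives
\[
\theta(T)\le\gamma+\alpha+\frac{Cn^3L^2\sqrt{\log N}}T+\frac3{L^2}.
\]
This is at most $\delta$ for $T=C_nL^2\sqrt{\log L}$ and large $L$, which proves \eqref{e:up}.

\begin{center}\textbf{Lower bound.}\end{center}

\step1 By comparison, we may replace the initial field $-B$ in $\Lambda$ by $-A/L$, where $A$ is a large constant. Let $\rho_t$ be the law of the resulting process. Bounding the entropy by its symmetrization and using Lemma~\ref{l:mom}, we get
\begin{equation}\label{e:ent0}
\Ent(\rho_t|\mu_{H^{\rm wall}})+\int_0^t\I(\rho_{t'})\,dt'\le\frac AL\int_\Lambda\big(m^{H^{\rm wall}}-m^{\rho_0}\big)\le CAL^2 .
\end{equation}

We check that $\rho_0$ still describes a droplet. Let $X'=(A/L)N^3\sigma_\T$. Since $\nabla X'\le A/L$, the measure $\mu_{-A/L}$ is dominated by the probability measure proportional to $e^{-X'}\mu_0$. Hence $\mu_{-A/L}(e^{X'})\le1/\mu_0(e^{-X'})$. Lemma~\ref{l:contour} and Jensen's inequality give $\mu_0(|\sigma_\T|)\ge1-2\gamma$. So, by symmetry,
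\[
\mu_0(e^{-X'})\ge\tfrac12\mu_0(e^{|X'|})\ge\tfrac12e^{(1-2\gamma)AN^3/L}.
\]
Lemma~\ref{l:box} with $F=e^{AL^2\sigma_\Lambda}$, for which $F^\otimes=e^{X'}$, and Jensen's inequality now give $\rho_0(\sigma_\Lambda)\le-1+2\gamma+C/A$. We fix $A$ so that
\begin{equation}\label{e:init}
\rho_0(\sigma_\Lambda+1)\le\alpha^2 .
\end{equation}

\step2 Let $q$ be the smallest power of two with $q^2\ge(24/\alpha)\log N$, and tile $\T$ by cubes of side $q$. Call such a cube $Q$ \emph{mixed} if $\alpha\le\sigma_Q+1\le2\alpha$. A mixed cube has $|\Ex(Q)|\ge\alpha q^3/2$. By Lemma~\ref{l:contour} with $l=q$, any $k$ given cubes are all mixed with $\mu_0$-probability at most $e^{-k\alpha q^2/4}$. Let $\mathcal N_U$ be the number of mixed cubes in $U$. Then
\[
\mu_0\big(e^{\alpha q^2\mathcal N_\T/8}\big)\le\big(1+e^{-\alpha q^2/8}\big)^{N^3}\le e .
\]
Lemma~\ref{l:box} gives $\mu_{H^{\rm wall}}(e^{\alpha q^2\mathcal N_\Lambda/8})\le e^{CL^2}$. By the entropy inequality and \eqref{e:ent0},
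\begin{equation}\label{e:mixed}
\rho_t(\mathcal N_\Lambda)\le CL^2/q^2\qquad\text{for all }t\ge0 .
\end{equation}

\step3 Let $\varsigma$ be the ramp that rises linearly from $0$ to $1$ on $[\alpha,2\alpha]$, and set
\[
\Phi=q^3\sum_{Q\subset\Lambda}\varsigma(\sigma_Q+1).
\]
In a cube $Q$, the fraction of unit cubes with $\ph(\square)\ge0$ is at most $\min(1,\sigma_Q+1)\le2\alpha+\varsigma(\sigma_Q+1)$. Hence
\[
1-\theta(t)\le2\alpha+L^{-3}\rho_t(\Phi).
\]
Since $\varsigma(y)\le y/(2\alpha)$, \eqref{e:init} gives $\rho_0(\Phi)\le\alpha L^3/2$. Only mixed cubes contribute to $\nabla\Phi$, so $\|\nabla\Phi\|_2^2\le Cq^3\mathcal N_\Lambda$. By \eqref{e:ent0} and \eqref{e:mixed},
\[
\rho_t(\Phi)-\rho_0(\Phi)\le\int_0^t\Big(\rho_{t'}\big(\|\nabla\Phi\|_2^2\big)\,\I(\rho_{t'})\Big)^{1/2}dt'\le C\sqrt{tq}\,L^2 .
\]
This is at most $\alpha L^3$ for $t\le L^2/(Cq)$. Since $q\le C_n\sqrt{\log L}$, we obtain \eqref{e:low}. \qed

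\section{Proof of Theorem~\ref{t:flat}: flat layers}\label{s:flat}

We use Subsection~\ref{ss:obst} with $\Omega$ the whole horizontal torus, $H^0=b$, and $L=D=N/8$. After a translation, $S=\Lambda_D$. By \eqref{e:omega}, we have $D\omega(D)\le CN^2$. Take $X=-\frac b2\ph(\mathbf 1_S)$. By FKG,
\[
\log\mu_b(e^X)=-\int_0^{b/2}\la\mathbf 1_S,m^{b-b'\mathbf 1_S}\ra\,db'\le-\frac b2\,|S|\,m_N(b/2).
\]
The initial field is at least $H^{3D}$. So Proposition~\ref{p:drag} with $T=t$ gives
\[
-\frac b2\int_S\E\ph_t\le\rho(X)\le-\frac b2\,|S|\,m_N(b/2)+CN^2+\frac{CN^4\sqrt{\log N}}t .
\]
Dividing by $b|S|/2$ yields \eqref{e:flat}. \qed

\section{Proofs of the lemmas}\label{s:lemmas}

\subsection{Moments and contours}

\begin{proof}[Proof of Lemma~\ref{l:mom}]
By (K4) and the convexity of $\log Z$, we have $m_N(1)\le C$. By GHS, $|m_N(b)|\le C(1+|b|)$ for all real $b$. This gives the bound on $m^\rho$, and hence the bound on $\log Z$.

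Since $\ph(\zeta)$ is increasing, it suffices to bound its tails under $\mu_{\pm2B}$. Write $\ph(\zeta)=\ph(\zeta-\bar\zeta)+\|\zeta\|_1\bar\ph$, where the bar denotes the average over $\T$. By (K2) and the Sobolev inequality, the first term is sub-Gaussian with variance parameter $C\|\zeta\|_{6/5}^2$. For the second term,
\[
\mu_{\pm2B}(e^{y\bar\ph})=\frac{Z(\pm2B+yN^{-3})}{Z(\pm2B)}\le e^{C|y|(1+|y|)}\qquad(y\in\R).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:contour}]
Let $Q$ have side $q$, and let $\Gamma\subset Q$ be $*$-connected. If $|\Gamma|>cq^2$, where $c$ is a small numerical constant, set $\hat\Gamma=Q$. Otherwise, the relative isoperimetric inequality shows that $Q\setminus\Gamma$ has a connected component with more than half of the cubes. In that case let $\hat\Gamma$ be the complement of this component in $Q$. In both cases $|\hat\Gamma|\le C|\Gamma|^{3/2}$. All constants in this proof are numerical.

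Let $\Ex(Q)$ be the union of the sets $\hat\Gamma$ over the $*$-components $\Gamma$ of the bad cubes in $Q$. If the bad cubes separate two cubes in $Q$, then a single $*$-component separates them \cite{DP,Ti}. Hence any two cubes outside $\Ex(Q)$ are joined by a path of good cubes. This gives (1).

A row parallel to $e_1$ that meets $\hat\Gamma$ either meets $\Gamma$ or is contained in $\hat\Gamma$. There are at most $|\Gamma|+|\hat\Gamma|/q\le C|\Gamma|$ such rows. So for $\Gamma\subset Q_i$, the number $y_\Gamma=|\hat\Gamma\cap U_i|/l$ is at most $C|\Gamma|$. Distinct components are disjoint. Expanding the product of the factors $1+(e^{y_\Gamma}-1)$ and using (K5), we bound the expectation in (2) by
\[
\prod_\Gamma\Big(1+p_0^{|\Gamma|}y_\Gamma e^{C|\Gamma|}\Big)\le\exp\Big(\frac1l\sum_i\sum_{\square\in U_i}\ \sum_{\Gamma\colon\square\in\hat\Gamma}(e^Cp_0)^{|\Gamma|}\Big).
\]
Here $\Gamma$ ranges over all $*$-connected subsets of the cubes $Q_i$. If $\square\in\hat\Gamma$ and $|\Gamma|=k$, then $\Gamma$ lies within distance $Ck^{3/2}$ of $\square$. There are at most $C^k$ such sets. The innermost sum is thus at most $\gamma$ when $p_0$ is small.
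\end{proof}

\subsection{Measures with a large mass}
Below, $|x|$ is the distance from $x$ to the origin on the torus.

\begin{lemma}\label{l:mass}
There are constants $s\ge1$ and $c>0$ such that, for all $r\ge s$,
\begin{equation}\label{e:SG}
\|S_r-G_r\|_1\le Cr^{-3/2},\qquad r\chi_{2r}\le\tfrac34,
\end{equation}
and such that $\int e^{c|x|}S_s+\|S_s\|_{5/2}\le C$.
\end{lemma}

\begin{proof}
For $m\ge1$, the counterterms \eqref{e:counter} satisfy $|c_a(m)-c_a(1)|\le Cm$. So for large $r$ there is an $m$ with $m^2+c_a(m)=r-4+c_a$, and $m^2=r+O(\sqrt r)$. The substitution $\ph(x)=m^{1/2}\ph'(mx)$ turns $\mu_{r,0}$ into the model in (K3) with coupling $\lambda/m$. Hence $\|S_r-G_{m^2}\|_1\le Cm^{-3}$. Since $\|G_{m^2}-G_r\|_1=|m^{-2}-r^{-1}|$, this gives \eqref{e:SG} for a suitable $s$.

By (K2) and $\chi_s\le C$, the Fourier transform of $S_s$ is bounded by $C/(1+|k|^2)$. The Hausdorff-Young inequality gives $\|S_s\|_{5/2}\le C$.

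For the decay, fix a coordinate $i$. Let $w(x)=\cosh(c|x_i|)-1$ and $y_r=r^2\int wS_r$. The Lebowitz inequality says that $-\partial_rS_r\le S_r*S_r$. Moreover, $S_r$ is even, and
\[
\tfrac12\big(w(x+x')+w(x-x')\big)\le w(x)+w(x')+w(x)w(x').
\]
With $\chi_r\le r^{-1}+Cr^{-3/2}$, these facts give
\[
-\partial_ry_r\le\big(Cr^{-3/2}+r^{-2}y_r\big)\,y_r .
\]
At fixed $a$ and for large $r$, the Griffiths inequality gives $S_r\le G_{r-4+c_a}$. Hence $\limsup_{r\to\infty}y_r\le\Delta w(0)\le2c^2$. If $c$ is small, integrating backwards from infinity yields $y_s\le1$. Combining the three coordinates and decreasing $c$ finishes the proof.
\end{proof}

The mass $s$ is fixed from now on. The next lemma turns the one-sided bound \eqref{e:DSS} into regularity, uniformly in the field.

\begin{lemma}\label{l:reg}
Let $F$ be nondecreasing and locally Lipschitz, and either bounded or linear. Let $J\in\R^\T$ be arbitrary, and set $u(x)=\Cov_{s,J}(\ph(x),F)\ge0$. For $\beta\in(0,1)$ and $0<|z|\le2$,
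\[
\|u\|_1+\frac{\|\tau_zu-u\|_1}{|z|^\beta}\le C_\beta\min\Big\{\mu_{s,J}\big(\|\nabla F\|_1\big),\ N^{3/2}\sup|F|\Big\}.
\]
\end{lemma}

\begin{proof}
\step1 Let $\ph$ have law $\mu_{s,J}$. For $r\ge s$, set $J_r=J+(r-s)\ph+\mathsf B_{r-s}$, with an independent Brownian motion $\mathsf B$. Given $(J_{r'})_{r'\le r}$, the law of $\ph$ is $\mu_{r,J_r}$. Let $m_r(J_r)$ be its mean, and let
\[
U_r(x)=\E\Cov_{r,J_r}(\ph(x),F)\ge0 .
\]
Then $u(x)=U_r(x)+\Cov(m_r(J_r)(x),F)$. By \eqref{e:DSS}, for fixed $\mathsf B$ the function
\[
\ph\mapsto(r-s)(S_r*\ph)(x)-m_r(J_r)(x)
\]
is nondecreasing. By FKG, its covariance with $F$ is nonnegative. Therefore
\begin{equation}\label{e:sub}
u\le U_r+(r-s)\,S_r*u .
\end{equation}

\step2 The same argument, started at the mass $r$, gives $U_r\le U_{2r}+rS_{2r}*U_r$. By \eqref{e:SG}, it follows that
\[
r\|U_r\|_1\le(1+Cr^{-1/2})\,2r\|U_{2r}\|_1 .
\]
Integration by parts gives $rU_r=\E\nabla F-\E\Cov_{r,J_r}(\nabla E_0,F)$. The last term tends to zero as $r\to\infty$, by martingale convergence, because $J_r/r\to\ph$. Iterating, we obtain
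\[
\|U_r\|_1\le Cr^{-1}\mu_{s,J}\big(\|\nabla F\|_1\big).
\]
On the other hand, \eqref{e:DSS} and the Cauchy-Schwarz inequality give $\|U_r\|_1\le(N^3\chi_r)^{1/2}\sup|F|$. Thus $\|U_r\|_1\le CAr^{-1/2}$, where $A$ is the minimum in the statement. In particular, $\|u\|_1=\|U_s\|_1\le CA$.

\step3 Let $K_r$ be convolution with the probability kernel $rG_r$. By \eqref{e:sub} and \eqref{e:SG}, the positive part of $u-K_ru$ has integral at most $CAr^{-1/2}$. Since $u-K_ru$ has integral zero,
\[
\|(1-K_r)u\|_1\le CAr^{-1/2}.
\]
The gradient estimate for the lattice heat kernel gives $\|(\tau_z-1)K_r\|_{1\to1}\le C\min(1,|z|\sqrt r)$. We decompose
\[
u=K_su+\sum_{r=s,4s,16s,\dots}\big(K_{4r}(1-K_r)u-K_r(1-K_{4r})u\big).
\]
This yields $\|\tau_zu-u\|_1\le CA\sum_{j\ge0}2^{-j}\min(1,2^j|z|)\le C_\beta A|z|^\beta$.
\end{proof}

\subsection{Noisy observations}
Let $\xi$ be a white noise on $\T$, independent of $\ph$, and let $\mathsf P$ be its law. For a field $H$, set
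\[
h=H/\sqrt s,\qquad k=h+\sqrt s\,\ph,\qquad\psi=k+\xi .
\]
Suppose that $\ph$ has law $\mu_H$. Completing the square shows that, given $\psi$, the law of $\ph$ is $\mu_{s,\sqrt s\psi}$. It also shows that $\psi$ has the law
\begin{equation}\label{e:nu}
\nu_H=\frac{Z(0)}{Z(H)}\,e^{W(\psi)+\la h,\psi\ra-\|h\|_2^2/2}\,\mathsf P .
\end{equation}
Here $W(\psi)=\log\mu_{s,0}(e^{\sqrt s\,\ph(\psi)})+\text{const}$ does not depend on $H$. The gradient $M=\nabla W$ is odd and commutes with translations, and
\[
\E[k\,|\,\psi]=h+M(\psi).
\]
Let $\Sigma(x,y)=s\Cov_{s,\sqrt s\psi}(\ph(x),\ph(y))$ be the Hessian of $W$. By \eqref{e:DSS}, $0\le\Sigma(x,y)\le sS_s(x-y)$. We apply Lemma~\ref{l:reg} to $F=\ph(x)$ and interpolate with the two bounds on $S_s$ from Lemma~\ref{l:mass}. For some $c>0$, all $\psi$, and $|z|\le2$, this gives
\begin{equation}\label{e:hess}
\big\|e^{c|\cdot-x|}(\tau_z-1)\Sigma(x,\cdot)\big\|_1\le C|z|^{7/8},\qquad\|(\tau_z-1)\Sigma(x,\cdot)\|_2\le C|z|^{1/7}.
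\end{equation}

We need a pair of dual norms. For $j\ge0$, let $A_j$ be the average of $\tau_z$ over $|z|_\infty\le2^{-j}$, and let $A_{-1}=0$. Note that $A_j$ is the identity for large $j$. The weight $w$ will be either $1$ or $w_x=1+|\cdot-x|$. Define
\begin{align*}
\|f\|_{\beta,w}&=\sup_{j\ge0}\ 2^{-\beta j}\max_{i,i'\in\{j-1,j\}}\|w^{-1}A_iA_{i'}f\|_\infty,\\
[u]_{\beta,w}&=\sum_{j\ge0}2^{\beta j}\|w\,(A_j-A_{j-1})u\|_1 .
\end{align*}
The identity $1=\sum_j(A_j^3-A_{j-1}^3)$ gives
\begin{equation}\label{e:dual}
|\la f,u\ra|\le3\,\|f\|_{\beta,w}\,[u]_{\beta,w}.
\end{equation}
By Jensen's inequality, $\|w^{-1}A_iA_{i'}f\|_\infty\le C2^{3i/p}\|w^{-1}A_{i'}f\|_p$. So, for a random $f$, for $0<\beta'<\beta<1$, and for $p\ge6/(\beta-\beta')$,
\begin{equation}\label{e:kolm}
\big\|\|f\|_{\beta,w}\big\|_\Lp\le C_{\beta,\beta'}\,\|w^{-1}\|_p\,\sup_{j,y}2^{-\beta'j}\|A_jf(y)\|_\Lp .
\end{equation}

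Set $\kappa=1/35$. The next lemma compares the values of a function at two white noises that are close only in a weak sense.

\begin{lemma}\label{l:gauss}
Let $F$ be smooth. Suppose that, everywhere on $\R^\T$,
\[
\|(\tau_z-1)\nabla F\|_2\le|z|^{1/7}\ \text{ for }|z|\le2,\qquad\la\nabla F,y\ra^2\le\int\Theta y^2\ \text{ for }y\in\R^\T,
\]
with a fixed function $\Theta\ge0$. Let $P$ be a convex combination of translations $\tau_z$ with $|z|\le\varrho\le2$. Let $\xi'=P\xi+(1-PP^*)^{1/2}\zeta$, where $\zeta$ is an independent white noise. Then, for $p\ge2$,
\[
\|F(\xi')-F(\xi)\|_\Lp\le C\sqrt p\,\big(1+\|\Theta\|_1^{1/2}\big)\varrho^\kappa .
\]
\end{lemma}

\begin{proof}
Let $\xi_j=A_j\xi+(1-A_j^2)^{1/2}\zeta$ and $F_j(\xi)=\E[F(\xi_j)|\xi]$. The Gaussian fields $\xi_\pm=(\xi\pm\xi_j)/2$ are independent, and $\xi_-$ has covariance $(1-A_j)/2$. Given $\xi_+$, the difference
\[
F(\xi)-F(\xi_j)=F(\xi_++\xi_-)-F(\xi_+-\xi_-)
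\]
is odd in $\xi_-$. By hypothesis, $\la\nabla F,(1-A_j)\nabla F\ra\le C2^{-2j/7}$. Gaussian concentration gives $\|F(\xi)-F_j(\xi)\|_\Lp\le C\sqrt p\,2^{-j/7}$. The same holds for $\xi'$, which is also a white noise.

Next, $|F_j(\xi')-F_j(\xi)|^2\le\int\Theta\,(A_j(\xi'-\xi))^2$. The Gaussian variable $A_j(\xi'-\xi)(y)$ has variance at most $\max_{|z|\le\varrho}\|(\tau_z-1)A_j(y,\cdot)\|_2^2\le C\varrho\,2^{4j}$. It remains to choose $2^{-j}$ comparable to $\varrho^{1/5}$.
\end{proof}

\begin{lemma}\label{l:M}
Suppose that $\ph$ has any law between $\mu_{-2B}$ and $\mu_{2B}$, and let $\psi=k+\xi$ as above. For $p\ge2$ and $|z|\le2$,
\[
\|M(\psi)(x)\|_\Lp\le C\sqrt p,\qquad\|M(\psi)(x+z)-M(\psi)(x)\|_\Lp\le C\sqrt p\,|z|^\kappa .
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be a deterministic function with values in $[0,1]$. Lemma~\ref{l:mom} gives $\|A_j(\zeta k)(y)\|_\Lp\le C\sqrt p\,2^{j/2}$. By \eqref{e:kolm},
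\begin{equation}\label{e:k}
\big\|\|\zeta k\|_{3/4,w_x}\big\|_\Lp\le C\sqrt p .
\end{equation}
By \eqref{e:hess}, we have $[\Sigma(x,\cdot)]_{3/4,w_x}\le C$ and $[(\tau_z-1)\Sigma(x,\cdot)]_{3/4,w_x}\le C|z|^{1/8}$.

The variable $M(\xi)(x)$ is centered and Lipschitz in $\xi$, so its $\Lp$ norm is at most $C\sqrt p$. By \eqref{e:dual}, it differs from $M(k+\xi)(x)$ by at most $C\|k\|_{3/4,w_x}$. This proves the first bound.

For the second bound, note that $M(\psi)(x+z)=M(\tau_zk+\tau_z\xi)(x)$. By \eqref{e:dual}, replacing $\tau_zk$ by $k$ costs at most $C|z|^{1/8}\|k\|_{3/4,w_x}$. To replace $\tau_z\xi$ by $\xi$, we condition on $k$ and apply Lemma~\ref{l:gauss} with $P=\tau_z$ to a multiple of $M(k+\cdot)(x)$. Its hypotheses hold with $\Theta=S_s(\cdot-x)$, by \eqref{e:hess}.
\end{proof}

\subsection{Additivity of the free energy}

\begin{proof}[Proof of Lemma~\ref{l:add}]
\step1 Let $\psi=k+\xi$ and $\psi'=k'+\xi'$ be independent observations for the fields $H$ and $H'$. Let $\psi_1,\psi_2$ be obtained by exchanging their restrictions to $Q$, and set
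\[
F(\psi,\psi')=W(\psi)+W(\psi')-W(\psi_1)-W(\psi_2).
\]
The exchange preserves $\mathsf P\otimes\mathsf P$. By \eqref{e:nu} and Jensen's inequality,
\[
\frac{Z(H_1)Z(H_2)}{Z(H)Z(H')}=\E e^{-F}\ge e^{-\E F}.
\]
The two pairs of fields play symmetric roles. It therefore suffices to show that $\E F\le CL^2$.

Write $\mathbf k=(k,k')$ and $\Xi=(\xi,\xi')$. Since $\E F(\Xi)=0$,
\[
\E F(\mathbf k+\Xi)=\int_0^1\E\la\mathbf k,\nabla F(y\mathbf k+\Xi)\ra\,dy .
\]
Jointly with $\mathbf k$, the argument $y\mathbf k+\Xi$ has the same law as $y(\mathbf k+\Xi)+\sqrt{1-y^2}\,\tilde\Xi$, where $\tilde\Xi$ is an independent copy of $\Xi$. In this representation we may replace the first factor $\mathbf k$ by $\E[\mathbf k\,|\,\mathbf k+\Xi]$. By Lemma~\ref{l:M}, the latter is bounded in $\Lt$ at every point. Hence
\begin{equation}\label{e:EF}
\E F\le C\sup_{y\in[0,1]}\int\|\nabla F(y\mathbf k+\Xi)(x)\|_\Lt\,dx .
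\end{equation}

\step2 Fix $x$. Let $U$ be whichever of $Q$ and $\T\setminus Q$ does not contain $x$, and let $d=1+\operatorname{dist}(x,U)$. Each of the two components of $\nabla F(x)$ is a difference of two values of $M(\cdot)(x)$ whose arguments agree outside $U$. On $U$, one argument is $yk+\xi$ and the other is $yk'+\xi'$.

We first exchange the noises on $U$. By the Gaussian Poincar\'e inequality and Lemma~\ref{l:mass}, this changes $M(\cdot)(x)$ in $\Lt$ by at most $C\|\mathbf 1_US_s(\cdot-x)\|_2\le Cd^{-5}$.

We then exchange $k$ and $k'$ on $U$. The function $\zeta=d^5w_x^{-5}\mathbf 1_U$ takes values in $[0,1]$, and $[w_x^5\Sigma(x,\cdot)]_{3/4,w_x}\le C$ by \eqref{e:hess}. So, by \eqref{e:dual}, the change is at most $Cd^{-5}\|\zeta(k-k')\|_{3/4,w_x}$. By \eqref{e:k}, its $\Lt$ norm is at most $Cd^{-5}$.

Since $\int d^{-5}\,dx\le CL^2$, the claim follows from \eqref{e:EF}.
\end{proof}

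\begin{proof}[Proof of Lemma~\ref{l:box}]
Let $H'$ equal $B$ on $\Lambda$ and $b$ elsewhere. The chessboard estimate gives
\begin{align*}
Z(H)\mu_H(F)&\le Z(B)^{1-1/n^3}\big(Z(b)\mu_b(F^\otimes)\big)^{1/n^3},\\
Z(H')&\le Z(b)^{1-1/n^3}Z(B)^{1/n^3}.
\end{align*}
Multiply the two bounds. By Lemma~\ref{l:add}, $Z(H)Z(H')\ge e^{-CL^2}Z(B)Z(b)$, and the claim follows.
\end{proof}

\subsection{Proof of the friction bound}\label{ss:fric}

\begin{proof}[Proof of Proposition~\ref{p:fric}]
Let $f=\partial_3H$. We have to bound $|\Cov_{\mu_H}(\ph(f),g)|$. All error terms below are uniform in $H$ and $g$.

\step1 We truncate the density. Let $g_R=\min(g,R)$. The entropy bound implies $\rho(g>R)\le C_N/\log R$. Since $g$ is nonincreasing, $\rho\preceq\mu_H$, so Lemma~\ref{l:mom} applies to $\rho$. It gives
\[
|\Cov_{\mu_H}(\ph(f),g-g_R)|\le C_N\,\rho(g>R)^{1/2}.
\]
We fix $R=R(N)$ so that this is at most $1/(4N)$.

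Let $\ph$ have law $\mu_H$, and let $\tilde g(\psi)=\E[g_R(\ph)|\psi]$. Then $\nabla\tilde g=\sqrt s\,\Cov_{s,\sqrt s\psi}(\ph,g_R)$. Lemma~\ref{l:reg}, applied to $-g_R$, shows that for every $\beta'<1$,
\begin{equation}\label{e:gt}
[\nabla\tilde g(\psi)]_{\beta',1}\le C_{\beta'}\min\Big\{\E\big[\|\nabla g\|_1\,\big|\,\psi\big],\ N^{3/2}R\Big\}.
\end{equation}

\step2 We use translation invariance. Let $\tau=\tau_{ae_3}$. The law of $\tau k+\xi$ is $\nu_{\tau H}$. By \eqref{e:nu}, this is the tilt of $\nu_H$ by $e^{a\la\partial_3h,\psi\ra}$. Since $\xi$ is independent of $\ph$, we have $\Cov(\la\partial_3h,\psi\ra,\tilde g)=\Cov_{\mu_H}(\ph(f),g_R)$. Hence
\begin{equation}\label{e:ward1}
\E\tilde g(\tau k+\xi)-\E\tilde g(k+\xi)=a\Cov_{\mu_H}(\ph(f),g_R)+O_N(a^2).
\end{equation}

We compute the left-hand side in a second way. For $y\in[0,1]$, set
\[
P_y=1+y(\tau-1),\qquad\psi_y=P_y\psi+(1-P_yP_y^*)^{1/2}\zeta,
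\]
where $\zeta$ is an independent white noise. The pair $(k,\psi_y)$ has the same law as $(k,P_yk+\xi)$. Moreover, $k$ and $\psi_y$ are conditionally independent given $\psi$. Therefore
\[
\frac d{dy}\E\tilde g(P_yk+\xi)=a\,\E\la\partial_3k,\nabla\tilde g(\psi_y)\ra=a\,\E\la Y(\psi),\nabla\tilde g(\psi_y)\ra,
\]
where $Y(\psi)=\partial_3(h+M(\psi))$. Comparing with \eqref{e:ward1}, we obtain
\begin{equation}\label{e:ward}
\Cov_{\mu_H}(\ph(f),g_R)=\int_0^1\E\la Y(\psi),\nabla\tilde g(\psi_y)\ra\,dy+o(1).
\end{equation}

The quantity $A_j\partial_3M$ is an average of vertical difference quotients of $M$ over a distance between $2^{-j}$ and $3$. So Lemma~\ref{l:M} gives $\|A_jY(x)\|_\Lp\le C\sqrt p\,2^{(1-\kappa)j}$. Let $\beta=1-\kappa/2$ and $\mathcal Y=\|Y(\psi)\|_{\beta,1}$. By \eqref{e:kolm},
\begin{equation}\label{e:Y}
\|\mathcal Y\|_\Lp\le C\sqrt p\,N^{3/p}\qquad\text{for }p\ge12/\kappa .
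\end{equation}
This holds when $\ph$ has law $\mu_H$, and also when it has law $\rho$.

\step3 We show that $\psi_y$ may be replaced by $\psi$ in \eqref{e:ward}. By \eqref{e:dual} and \eqref{e:Y}, it suffices to prove that
\begin{equation}\label{e:replace}
\big\|[\nabla\tilde g(\psi_y)-\nabla\tilde g(\psi)]_{\beta,1}\big\|_\Lt=o(1),\qquad\text{uniformly in }y.
\end{equation}
Use the second bound in \eqref{e:gt} with some $\beta'>\beta$. It shows that the random variable in \eqref{e:replace} is bounded by $C_N$, and that the terms with large $j$ in its definition have a uniformly small sum. It is thus enough to prove, for fixed $j$ and uniformly in $x$, that $F(\psi_y)-F(\psi)\to0$ in probability, where
\[
F(\psi)=(A_j\nabla\tilde g(\psi))(x)=\sqrt s\,\Cov_{s,\sqrt s\psi}\big((A_j\ph)(x),g_R\big).
\]

The function $F$ is bounded by $C_{N,j}$. Its derivative in a direction $u$ is a third centered moment, so $|\la\nabla F,u\ra|\le C_{N,j}\la u,\Sigma u\ra^{1/2}$. By Schur's test and \eqref{e:hess},
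\[
\|\Sigma\|_{2\to2}\le C,\qquad\|(\tau_z-1)\Sigma(\tau_{-z}-1)\|_{2\to2}\le C|z|^{7/16}.
\]
Hence $F/C_{N,j}$ satisfies the hypotheses of Lemma~\ref{l:gauss} with $\Theta=1$. That lemma, with $P=P_y$ and $\varrho=a$, gives the desired convergence when $\psi$ has law $\mathsf P$.

The Gaussian logarithmic Sobolev inequality and Lemma~\ref{l:M} give
\[
\Ent(\nu_H|\mathsf P)\le\tfrac12\E\|h+M(\psi)\|_2^2\le CN^3,
\]
uniformly in $a$. By the entropy inequality, convergence in probability carries over from $\mathsf P$ to $\nu_H$. This proves \eqref{e:replace}.

\step4 We combine the previous steps with \eqref{e:dual} and the first bound in \eqref{e:gt}. For small $a$,
\begin{align*}
|\Cov_{\mu_H}(\ph(f),g)|&\le C\,\E\big[\mathcal Y\,\|\nabla g(\ph)\|_1\big]+\frac1{2N}\\
&=C\,\E_\rho\big[\mathcal Y\,\|\nabla\log g(\ph)\|_1\big]+\frac1{2N},
\end{align*}
where $\E_\rho$ means that $\ph$ has law $\rho$. Since $\|\cdot\|_1\le N^{3/2}\|\cdot\|_2$, for every $K>0$ the last expectation is at most
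\[
K\,\V(\rho)+N^{3/2}\big(\E_\rho(\mathcal Y-K)_+^2\big)^{1/2}\,\I(\rho)^{1/2}.
\]
Take $p=10\log N$ in \eqref{e:Y}, and $K=C\sqrt{\log N}$ with $K\ge e\|\mathcal Y\|_\Lp$. Then
\[
\E_\rho(\mathcal Y-K)_+^2\le K^2e^{-p}=K^2N^{-10}.
\]
For large $N$, the term containing $\I(\rho)$ therefore contributes at most $\I(\rho)^{1/2}/N\le(1+\I(\rho))/(2N)$. This completes the proof.
\end{proof}

\end{document}
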